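\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\one}{{\bf 1}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cZ}{{\cal Z}}

\begin{document}

\title{Gaussian Fluctuations and the Non-Cutoff Boltzmann Correction in Singular Mean-Field Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider classical particles in $\bR^d$ with the repulsive force $|x|^{-\gamma}$ in the mean-field scaling, without cutoff and without noise. Known derivations of the Vlasov equation for data with a phase-space density stop at $\gamma=(d+1)/2$, where collisions with large deflection angles appear. For every $\theta>0$ and all sufficiently large $d$, we treat the range $d/2\le\gamma\le(1-\theta)d$ and determine the leading deviation from the Vlasov evolution, on an explicit time interval. The deviation satisfies a central limit theorem if $\gamma<(2d+1)/3$. Above this exponent it becomes deterministic, and it is generated by the Boltzmann collision operator without angular cutoff.
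\end{abstract}

\section{Introduction}

A system of $N$ identical classical particles in $\bR^d$ is described by their positions and velocities $z_i=(x_i,v_i)$. In the mean-field regime, the force between two particles is of order $1/N$. We consider repulsive power laws, so that Newton's equations are
\begin{equation}\label{eq:newton}
\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad K(x)=\frac{x}{|x|^{\gamma+1}}.
\end{equation}
We write $s=\gamma-1>0$; the pair potential is $|x|^{-s}/s$. By conservation of energy, solutions with distinct initial positions exist for all times. If the particles are initially almost independent, with density $f_0$, the empirical measure $\mu_t=N^{-1}\sum_i\delta_{z_i(t)}$ is expected to follow the Vlasov equation
\begin{equation}\label{eq:vlasov}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E_t=K*f_t .
\end{equation}
Here and below, $K*\nu\,(x)=\int K(x-x')\,\nu(dx'dv')$.

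Two scales measure the strength of the singularity:
\begin{equation}\label{eq:scales}
b=N^{-1/s},\qquad \kappa=Nb^{d-1}=b^{d-\gamma}.
\end{equation}
Two particles passing at distance $b$ are deflected by an angle of order one, and $\kappa$ is the fraction of particles expected to undergo such a collision in unit time. This fraction tends to zero exactly when $\gamma<d$, which is therefore the natural range for (\ref{eq:vlasov}). The total number $N\kappa$ of these collisions, however, diverges as soon as $\gamma>(d+1)/2$. In high dimension, the best available result ends at this exponent.

\begin{theorem}[Theorem 1.1 and Corollary 1.2 in \cite{DJ2}]\label{thm:DJ}
Consider particles on the torus of dimension $d\ge6$, with a force in $W^{1,2d/(d+3)}$; this allows singularities of order $\gamma<(d+1)/2$. Let $f$ be a smooth positive solution of the Vlasov equation satisfying the decay and derivative bounds \cite[(1.9)]{DJ2}, and let the initial law be $f_0^{\otimes N}$. Then, for short times, the marginals converge to the tensor powers of $f_t$, and $\sqrt N(\mu_t-f_t)$ converges in law to a Gaussian solution of the linearized Vlasov equation.
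\end{theorem}

The proof of this theorem describes the limit of the likelihood ratio between the law of the particles and $f_t^{\otimes N}$. As its authors point out, $(d+1)/2$ is critical for this approach, although the mean-field limit may still be expected to hold there.

For smooth forces, the mean-field limit goes back to \cite{BH,Do} and the central limit theorem to \cite{BH}; corrections of order $1/N$ were studied in \cite{Du}. Singularities with $\gamma<1$ were treated in \cite{HJ}, square integrable forces in \cite{BDJ}, and the planar Coulomb force in \cite{DJ1}. Other results allow a cutoff depending on $N$ \cite{HJ,LP,FP}, a vanishing noise \cite{NN}, or monokinetic data \cite{Se}. Very recently, the short-time limit was established in \cite{HL1,HL2} for $d=3$ and $\gamma=2$, a case lying exactly on the line $\gamma=(d+1)/2$.

In this paper we enter the regime in which the number of large-angle collisions is a positive power of $N$. For any $\theta>0$ and large $d$, we show that (\ref{eq:vlasov}) is valid up to $\gamma=(1-\theta)d$, and we compute the next order. Two effects compete: the sampling error, of size $N^{-1/2}$, and the collisions, of size $\kappa$. They balance at $\gamma=(2d+1)/3$, which turns out to be the exact limit of validity of the central limit theorem. The collisions enter through the nonlinear Boltzmann operator of the untruncated power law. The method requires large dimension, and it does not reach the Coulomb exponent $d-1$.

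The Boltzmann operator has been derived from Newton's equations in the Boltzmann--Grad limit for hard spheres and for potentials of finite range \cite{La,GST,PSS}. Linear equations without angular cutoff were obtained in \cite{DP,Ay}. In our scaling the collisions are a correction rather than a leading effect. On the other hand, all particles interact at all times, and every collision amplifies the influence of the distant ones.

To control this influence, we compare (\ref{eq:newton}) with a system of finite range moving in the field $E$. In that system each trajectory depends on a bounded number of particles, which form a backward cluster in the sense of \cite{La,APST}. The main deterministic estimate states that any such cluster amplifies perturbations by at most $b^{-a}$, with $a$ independent of $d$ and $\gamma$. This covers multiple collisions, recollisions and slow encounters. In high dimension $b^{-a}$ is a small power of $N$, and the comparison closes. The estimate adapts the dispersive arguments used to bound the number of collisions in finite systems \cite{Va,Il}. Exact dynamics within small groups, and bounds on the duration of their encounters, also play a central role in \cite{HL1}.

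\section{Initial data, linearized dynamics and collisions}\label{sec:setup}

Let $f\in C^\infty([0,T]\times\bR^{2d})$ be a compactly supported solution of (\ref{eq:vlasov}), with $f_0$ a probability density. For $\gamma<d-1$ the kernel $\nabla K$ is locally integrable, and the method of characteristics gives such a solution, for some $T>0$, from every $f_0\in C_c^\infty$. We denote by $\Phi_t$ the characteristic flow and set $H=\sup_{t\le T}\|\nabla E_t\|_\infty$.

As is usual in the derivation of collisional equations, we exclude initial overlaps. For $M\le N$, let
\begin{equation}\label{eq:init}
F_M(z_1,\dots,z_M)=\frac1{\cZ_M}\prod_{i=1}^Mf_0(z_i)\prod_{i<j}\one(|x_i-x_j|\ge b),
\end{equation}
where $\cZ_M$ is the normalization and $b$ is given by (\ref{eq:scales}). The initial data for (\ref{eq:newton}) have law $F_N$. Integrating over one particle gives $(1-CNb^d)\cZ_M\le\cZ_{M+1}\le\cZ_M$, and $Nb^d=\kappa b\to0$. Hence, for large $N$,
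\begin{equation}\label{eq:fact}
F_M\le2^kf_0^{\otimes k}\otimes F_{M-k}.
\end{equation}
In the same way, for fixed $k$, the $k$-particle marginal of $F_N$ is
\begin{equation}\label{eq:marg}
\big(1+O(Nb^d)\big)\,f_0^{\otimes k}\prod_{i<j\le k}\one(|x_i-x_j|\ge b).
\end{equation}
Given all the other particles, $z_i(0)$ has a density bounded by $(1+CNb^d)f_0$. The same is then true given $z_1(0),\dots,z_{i-1}(0)$. Successive maximal couplings therefore produce independent variables $\bar z_i(0)$ with law $f_0$ such that
\begin{equation}\label{eq:coupling}
\PP\big(z_i(0)\ne\bar z_i(0)\big)\le CNb^d .
\end{equation}
We set $\bar z_i(t)=\Phi_t(\bar z_i(0))$ and denote their empirical measure by $\bar\mu_t$.

To describe deviations from (\ref{eq:vlasov}), we fix a smooth function $\ph$ on $\bR^{2d}$, bounded with all its derivatives. Let $\ph_t$ solve the dual linearized equation
\begin{equation}\label{eq:dual}
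\partial_t\ph_t+v\cdot\nabla_x\ph_t+E_t\cdot\nabla_v\ph_t+\int K(x'-x)\cdot\nabla_v\ph_t(z')f_t(z')\,dz'=0,\qquad\ph_T=\ph .
\end{equation}
After an integration by parts in $v'$, the last term is a bounded operator on each space $C^k_b$. Duhamel's formula thus gives a unique solution, which is bounded with all its derivatives in $z$. With the convention $K(0)=0$, define
\[
\cB_t(\nu,\nu')=\iint K(x-x')\cdot\nabla_v\ph_t(z)\,\nu(dz)\,\nu'(dz').
\]
Equations (\ref{eq:newton}), (\ref{eq:vlasov}) and (\ref{eq:dual}) give
\[
\partial_t\langle\mu_t,\ph_t\rangle=\cB_t(\mu_t,\mu_t)-\cB_t(\mu_t,f_t)-\cB_t(f_t,\mu_t),\qquad
\partial_t\langle f_t,\ph_t\rangle=-\cB_t(f_t,f_t).
\]
Consequently,
\begin{equation}\label{eq:identity}
\langle\mu_T-f_T,\ph\rangle=\langle\mu_0-f_0,\ph_0\rangle+\cR_N,\qquad
\cR_N=\int_0^T\cB_t(\mu_t-f_t,\mu_t-f_t)\,dt .
\end{equation}

On the scale $b$, an isolated collision is governed by the two-body problem
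\begin{equation}\label{eq:twobody}
\dot\zeta=v-v_*,\qquad\dot v=K(\zeta),\qquad\dot v_*=-K(\zeta).
\end{equation}
For incoming velocities $v,v_*$, with $u=v-v_*$, and an impact parameter $r\in u^\perp$, let $v',v_*'$ be the outgoing velocities. The Boltzmann operator is defined by
\begin{equation}\label{eq:Q}
\begin{split}
\langle Q(f),\ph\rangle=\frac12\int&dx\,dv\,dv_*\,f(x,v)f(x,v_*)\,|u|\\
&\times\lim_{L\to\infty}\int_{r\in u^\perp,\,|r|\le L}\big[\ph(x,v')+\ph(x,v_*')-\ph(x,v)-\ph(x,v_*)\big]\,dr .
\end{split}
\end{equation}
Its total cross-section is infinite. The expression is nevertheless finite for $(d+1)/2<\gamma<d$, as the estimates in Section \ref{sec:few} show.

\section{The Central Limit Theorem and the Boltzmann Correction}\label{sec:main}

With these definitions, our main theorem reads as follows.

\begin{theorem}\label{thm:main}
For every $\theta\in(0,1/10]$ there is $d_0(\theta)$ with the following property. Let $d\ge d_0$, $d/2\le\gamma\le(1-\theta)d$ and $T^2H\le1/2$. Let the particles solve (\ref{eq:newton}) with initial law $F_N$, and set
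\[
\sigma_T^2=\langle f_0,\ph_0^2\rangle-\langle f_0,\ph_0\rangle^2,\qquad m_T=\int_0^T\langle Q(f_t),\ph_t\rangle\,dt ,
\]
the latter for $\gamma>(d+1)/2$. Then, as $N\to\infty$:
\begin{itemize}
\item[(i)] If $\gamma<(2d+1)/3$, then $\sqrt N\langle\mu_T-f_T,\ph\rangle$ converges in law to a Gaussian variable with mean zero and variance $\sigma_T^2$.
\item[(ii)] If $\gamma=(2d+1)/3$, the same holds with mean $m_T$.
\item[(iii)] If $\gamma>(2d+1)/3$, then $\kappa^{-1}\langle\mu_T-f_T,\ph\rangle\to m_T$ in probability.
\end{itemize}
\end{theorem}

On the way, we prove the mean-field limit for the individual trajectories. For this statement, $T^2H$ may be large.

\begin{theorem}\label{thm:traj}
For every $\theta\in(0,1/10]$ and $\Lambda>0$ there is $d_0(\theta,\Lambda)$ with the following property. Let $d\ge d_0$, $d/2\le\gamma\le(1-\theta)d$, $T^2H\le\Lambda$, and $p=d/\gamma$. Then, with $F_N$-probability tending to one,
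\[
\frac1N\sum_{i=1}^N\sup_{t\le T}\big|z_i(t)-\Phi_t(z_i(0))\big|^p\le N^{1-p}(\log N)^2 .
\]
\end{theorem}

If $\gamma<d/2+1$, then $N^2b^d\to0$, and the total variation distance between $F_N$ and $f_0^{\otimes N}$ tends to zero. In this range, which contains the critical exponent $(d+1)/2$, both theorems therefore hold for independent data as well. For $\gamma>d/2+1$, independent samples contain pairs whose potential energy is a positive power of $N$. The purpose of the exclusion in (\ref{eq:init}) is to remove them.

The restriction $T^2H\le1/2$ is used only to prevent the field $E$ from refocusing two particles after they have collided. The dimension $d_0$ produced by the proof is very large, and we have not tried to optimize it.

By (\ref{eq:identity}), Theorem \ref{thm:main} reduces to the evaluation of $\cR_N$.

\begin{lemma}\label{lm:rem}
Under the assumptions of Theorem \ref{thm:main}, $\kappa^{-1}\cR_N\to m_T$ in probability if $\gamma\ge(\frac12+\theta)d$, and $\sqrt N\,\cR_N\to0$ in probability otherwise.
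\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (\ref{eq:coupling}), $\E|\langle\mu_0-\bar\mu_0,\ph_0\rangle|\le C\kappa b=o(\kappa)$. The classical central limit theorem applies to $\sqrt N\langle\bar\mu_0-f_0,\ph_0\rangle$. Finally, the exponent in $\sqrt N\kappa=N^{1/2-(d-\gamma)/s}$ has the sign of $\gamma-(2d+1)/3$. The three assertions now follow from (\ref{eq:identity}) and Lemma \ref{lm:rem}.
\end{proof}

\section{Key bounds on the truncated dynamics}\label{sec:bds}

In this section and the next, we work under the assumptions of Theorem \ref{thm:traj}. We set
\[
\eta=\theta^2/8,\qquad\lambda=N^{-\eta},\qquad R=b^{1-\eta},\qquad\kappa_R=NR^{d-1},\qquad n=\lceil10/\theta\rceil .
\]
For large $d$ we have $s\ge d/3$, and therefore
\begin{equation}\label{eq:par}
\frac1{NR^s}=\lambda,\qquad\kappa\le N^{-\theta},\qquad\kappa_R\le\kappa N^{3\eta}\le N^{-3\theta/4},\qquad R^{d-\gamma}=\kappa^{1-\eta}\le\kappa N^{2\eta}.
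\end{equation}
Moreover, $\kappa\le N^{1-p}\le\kappa/b$.

Constants $c,C$, and those implicit in $\lesssim$, may depend on everything except $N$. We write $X\prec Y$ if $X\le b^{-a}Y$ for large $N$, with an exponent $a$ \emph{depending only on $\theta$ and $\Lambda$}. This notation absorbs constants and powers of $\log N$, and it is used finitely many times. Since $b^{-1}\le N^{3/d}$, we can choose $d_0$ so that each of these factors, as well as $b^{-3}$, is at most $\lambda^{-\theta/10}$.

Put $\omega=\lambda^\theta$ if $\gamma\ge(\frac12+\theta)d$, and $\omega=1$ otherwise. In the first case $p\le(d-1)/s\le2-2\theta$ for large $d$. In both cases $p\le2$ and $(d-1)/s\le2+1/s$. It follows that
\begin{equation}\label{eq:omega}
\lambda^{2-p}\le\omega,\qquad\lambda R^{d-\gamma}=\kappa\lambda^{2-(d-1)/s}\prec\kappa\omega,\qquad
\Sigma:=\frac{R^{d-2\gamma-2}}{N}=\lambda R^{d-\gamma-3}\prec\kappa\omega .
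\end{equation}

Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$. We decompose $K=K^<+K^>$, where $K^<(x)=\chi(|x|/R)K(x)$. The compactly supported potential $V^<$ of $K^<$ is non-negative and satisfies $0\le|x|^{-s}/s-V^<(x)\le CR^{-s}$. The truncated dynamics is
\begin{equation}\label{eq:trunc}
\dot{\wt x}_i=\wt v_i,\qquad\dot{\wt v}_i=E_t(\wt x_i)+\frac1N\sum_{j\ne i}K^<(\wt x_i-\wt x_j),\qquad\wt z_i(0)=z_i(0).
\end{equation}
We will also consider (\ref{eq:trunc}) for $M\le N$ particles, with the same coupling $1/N$ and initial law $F_M$.

Fix a constant $W$, to be chosen below, and let $\Omega_t$ be the event that all speeds in (\ref{eq:trunc}) are at most $W$ on $[0,t]$. We fix a ball $B\subset\bR^d$ containing a unit neighbourhood of all positions that are possible on these events, and of the spatial support of $f$.

Given $t\le T$, choose times $t=t_0\ge t_1\ge\dots\ge t_q=0$ with steps at most $R/W$ and $1\le q\le C/R$. Given a set of labels $S=S_{-1}$, let $S_l$, for $0\le l<q$, be the smallest set containing $S_{l-1}$ whose distance from all other particles at time $t_l$ exceeds $4R$. On $\Omega_t$ this distance exceeds $2R$ throughout $[t_{l+1},t_l]$, so that $S_l$ and its complement do not interact during this interval. We call $\cC(S,t)=S_{q-1}$ the backward cluster of $S$.

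\begin{lemma}\label{lm:cluster}
There is $C$ such that, for large $N$, all $M\le N$, $|S|=k\ge1$, $m\ge0$, $t\le T$, and all measurable $A\subset B^k$,
\[
\PP\big(\Omega_t,\ |\cC(S,t)|\ge k+m,\ (\wt x_i(t))_{i\in S}\in A\big)\le C^k(C\kappa_R)^m|A| .
\]
\end{lemma}

\begin{proof}
Since $\kappa_R\to0$, it suffices to treat $|\cC(S,t)|=k+m$ and to sum a geometric series. To each added particle we assign the step $l$ at which it is added, and a parent, added before it, within distance $4R$ at time $t_l$. This defines a forest rooted in $S$. There are at most $N^m(k+m)^mq^m/m!$ choices of labels, parents and steps.

Fix one choice. As new coordinates we take the phases of $S$ at time $t$, those of $S_l\setminus S_{l-1}$ at time $t_l$, and those of the remaining $M-k-m$ particles at time $0$. On the event considered, they are obtained from the configuration at time $t$ by applying successively, for $l=0,\dots,q-1$, the backward flow of the isolated complement of $S_l$ from $t_l$ to $t_{l+1}$. This change of variables is injective and preserves Lebesgue measure.

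By Liouville's theorem and (\ref{eq:fact}), the probability density is at most $C^{k+m}$ times $F_{M-k-m}$, evaluated at the last group of coordinates. We integrate this group first. The position of the parent of a particle added at step $l$ is either a coordinate itself or a function of the coordinates of $S_{l-1}$. We can therefore integrate the added particles in reverse order, and each contributes at most $CR^d$. The roots contribute $C^k|A|$. The claim follows from $(k+m)^m/m!\le e^{k+m}$ and $NqR^d\le C\kappa_R$.
\end{proof}

We say that points $y_1,\dots,y_N\in B$ are \emph{well spread} if every ball of radius $r$ contains at most $C(\log N+Nr^d)$ of them.

\begin{proposition}\label{prop:good}
One can choose $W$ so that the following holds on an event $\cG\subset\Omega_T$ with $\PP(\cG)\to1$.
\begin{itemize}
\item[(a)] $|\cC(\{i\},T)|\le n$ for all $i$, and $|\wt x_i(t)-\wt x_j(t)|\ge c_0b$ for all $i\ne j$, $t\le T$, with a constant $c_0\in(0,1)$.
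\item[(b)] The set $I_0$ of labels with $\cC(\{i\},T)\ne\{i\}$ or $z_i(0)\ne\bar z_i(0)$ has at most $N^{1-\theta/2}$ elements.
\item[(c)] The families $(\wt x_i(t))$ and $(\bar x_i(t))$ are well spread for all $t\le T$.
\item[(d)] For $h=1$, and for $h$ any component of $\nabla_v\ph_t$, we have $|K^>*(h(\bar\mu_t-f_t))|\prec\lambda$ on $[0,T]\times B$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that $\Omega_t$ holds and $|\cC(\{i\},t)|\le n$. Consider the kinetic energy plus the interaction energy $N^{-1}\sum V^<$ of the current set $S_l$. At time $0$ it is bounded by a constant, because of the exclusion in (\ref{eq:init}). Its square root grows at a rate at most $\sqrt n\|E\|_\infty$, and it can only decrease when particles leave the set. It is therefore bounded on $[0,t]$, independently of $W$. We choose $W$ so that the resulting bound on $|\wt v_i|$ is at most $W-1$. The same energy bound keeps all other particles at distance $c_0b$ from $\wt x_i$.

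The total energy is always at most $CN^2$. Hence all accelerations are bounded by $Cb^{-1}N^{1+2\gamma/s}\le N^4$. Take a grid of $O(N^4)$ times, containing $0$ and $T$, with mesh at most $N^{-4}$. By Lemma \ref{lm:cluster}, outside an event of probability $CN^5\kappa_R^n=o(1)$, there are no $i$ and no grid time $t$ for which $\Omega_t$ holds and $|\cC(\{i\},t)|>n$. In that case $\Omega_t$ implies that the speeds at time $t$ are at most $W-1$, and thus at most $W$ until the next grid time. Induction proves $\Omega_T$ and (a).

Part (b) follows from $\E\,\one_{\Omega_T}|I_0|\lesssim N\kappa_R$. By Lemma \ref{lm:cluster} with $m=0$, the probability that $\Omega_t$ holds and a given ball of radius $r$ contains at least $k$ particles at time $t$ is at most $(CNr^d)^k/k!$. We take $k=C'(\log N+Nr^d)$ and a union bound over dyadic radii $r\ge R$ and over centres and times in grids of mesh $R$. Since speeds are bounded and $NR^d\le1$, this proves (c) for $\wt x$. The proof for $\bar x$ is the same.

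In (d) we average $N$ independent variables, bounded by $CR^{-\gamma}=CN\lambda/R$ and with variance at most $CN\Sigma$. Bernstein's inequality, on a net of polynomial size in $(t,x)$, gives the bound $C(\Sigma^{1/2}+\lambda/R)\log N\prec\lambda$.
\end{proof}

We end this section with a consequence of (c). Let $g(x)=(R+|x|)^{-\gamma-2}$. On bounded sets, $K^>$ and its first two derivatives are $\lesssim g$, and
\begin{equation}\label{eq:secant}
|K^>(x)-K^>(x')|\lesssim|x-x'|\,\big(g(x)+g(x')\big).
\end{equation}
Let $(y_j)$ be well spread, and let $\alpha_j\in[0,1]$ have average $\alpha$. Summing over dyadic shells up to the radius $\alpha^{1/d}$, and bounding $g$ by its maximum outside, we find
\[
\frac1N\sum_j\alpha_j\,g(x-y_j)\lesssim\lambda R^{-3}\log N+\alpha^{1-(\gamma+2)/d}.
\]
Since $1-(\gamma+2)/d\ge\theta/2$, we obtain, uniformly in $x$,
\begin{equation}\label{eq:rows}
\frac1N\sum_jg(x-y_j)\lesssim1,\qquad\text{and}\qquad\frac1N\sum_j\alpha_j\,g(x-y_j)\prec\lambda\quad\text{if }\alpha\le N^{-\theta/2}.
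\end{equation}

\section{Comparison of Dynamics}\label{sec:comp}

To compare (\ref{eq:newton}) with (\ref{eq:trunc}), we need to know that the close encounters within a cluster occupy few time intervals at each scale. The next lemma is stated in units of length and time in which $b=1$. The internal energy of a group is its kinetic energy relative to the centre of mass plus $\sum_{i<j}|y_i-y_j|^{-s}/s$.

\begin{lemma}\label{lm:cover}
For each $n\ge1$ there are $\eps_n>0$ and $a_n<\infty$, depending only on $n$, with the following property. Let $s\ge2$ and $\Gamma\ge1$. Suppose that at most $n$ particles satisfy, on a compact interval $J$,
\[
\ddot y_i=\sum_{j\ne i}K(y_i-y_j)+G_i(t),\qquad|G_i-G_j|\le L(t)|y_i-y_j|,\qquad|J|\int_JL\le\eps_n ,
\]
and that their internal energy is at most $w^2/2$ on $J$. Let $\cN(h)$ be the least number of intervals of length $h$ needed to cover the times $t\in J$ at which $\Gamma|y_i-y_j|^{-s-2}\ge h^{-2}$ for some $i\ne j$. Then
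\[
\sum_{h\in2^{\bZ},\ h\le|J|}\cN(h)\le a_n\log_2\big(2+|J|w^{1+2/s}\big)+C(n,s,\Gamma).
\]
\end{lemma}

The essential point is that $s$ and $\Gamma$ do not affect the coefficient $a_n$. The proof is postponed to Section \ref{sec:few}.

\begin{proposition}\label{prop:comp}
On $\cG$, we have $\max_i\sup_{t\le T}|z_i(t)-\wt z_i(t)|\prec\lambda$.
\end{proposition}

\begin{proof}
We argue up to the first time at which $\max_i|x_i-\wt x_i|=c_0b/4$. Since the asserted bound is $o(b)$, this time is in fact never reached. Until then, the points $x_i$ are well spread. Let
\[
e(t)=\sup_{x\in B}|K^>*\mu_t(x)-E_t(x)| .
\]
A particle $j\notin I_0$ feels no force $K^<$ in either system, and so $|x_j(t)-\bar x_j(t)|\lesssim\int_0^te$. We write
\[
K^>*\mu_t-E_t=K^>*(\mu_t-\bar\mu_t)+K^>*(\bar\mu_t-f_t)-K^<*f_t .
\]
The second term is $\prec\lambda$, and the third is $O(R^{d-\gamma})$. In the first term we use (\ref{eq:secant}), together with the first bound in (\ref{eq:rows}) for $j\notin I_0$ and the second one for $j\in I_0$. Gronwall's inequality then gives
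\begin{equation}\label{eq:e}
e(t)\prec\lambda .
\end{equation}

Now fix $i$, and let $S(t)$ be the current set in the construction of $\cC(\{i\},T)$. It contains $i$, has at most $n$ elements, and decreases with $t$. In both systems, $K^<$ does not couple $S(t)$ to its complement. Let $Y$ and $Y_1$ be the maxima of $|x_j-\wt x_j|$ and of $|v_j-\wt v_j|$ over $j\in S(t)$. Apart from downward jumps,
\[
\dot Y\le Y_1,\qquad\dot Y_1\le(A+H)Y+e,\qquad A(t)=\Gamma b^s\max_{j\ne l\in S(t)}|\wt x_j-\wt x_l|^{-s-2},
\]
for a constant $\Gamma$, with $A=0$ if $S(t)=\{i\}$. Define
\[
\ell(t)=\min\Big\{T,\ \inf_{t'\in[0,T]}\big(|t-t'|+A(t')^{-1/2}\big)\Big\}.
\]
This function is $1$-Lipschitz, $\ell\ge cb$, and $A\le\ell^{-2}$. Hence $X=Y/\ell+Y_1$ satisfies
\begin{equation}\label{eq:X}
\dot X\le(2/\ell+HT)X+e,\qquad X(0)=0 .
\end{equation}
Let $\cN_i(h)$ be the number of intervals of length $h$ needed to cover $\{A\ge h^{-2}\}$. For $h\le T$, the set $\{\ell<h\}$ has measure at most $3h\,\cN_i(h)$. Thus
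\begin{equation}\label{eq:ell}
\int_0^T\frac{dt}{\ell}\le2+6\sum_{h\in b2^{\bZ},\ cb\le h\le T}\cN_i(h).
\end{equation}

The truncated dynamics of $S(t)$ is the dynamics with the full force $K/N$ in the external field
\[
E_t(x)-\frac1N\sum_{l\in S(t)}K^>(x-\wt x_l).
\]
This field has Lipschitz constant at most $H+C\lambda R^{-2}=H+o(1)$. We can therefore divide $[0,T]$ into intervals $J$, whose number depends only on $n$ and $\Lambda$, such that $S(t)$ is constant on each of them and $|J|^2(H+o(1))\le\eps_n$. We rescale lengths and times by $b$ and apply Lemma \ref{lm:cover} on each $J$. By the proof of Proposition \ref{prop:good}, we may take $w\le C$. For $h>|J|$, a single interval covers $J$. It follows that (\ref{eq:ell}) is at most $a\log(1/b)+C$, where $a$ depends only on $n$ and $\Lambda$. Now (\ref{eq:e}) and (\ref{eq:X}) yield $X\prec\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:traj}]
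Let $D_i(t)=\sup_{t'\le t}|z_i(t')-\bar z_i(t')|$. On $\cG$, these quantities are bounded and, by (\ref{eq:secant}),
\[
\begin{split}
D_i(t)\lesssim D_i(0)+\int_0^t\Big[&D_i+\xi_i^<+\xi_i^>+R^{d-\gamma}\\
&+\frac1N\sum_j\big(g(x_i-x_j)+g(\bar x_i-\bar x_j)\big)(D_i+D_j)\Big]dt',
\end{split}
\]
where $\xi_i^<=|K^<*\mu_{t'}(x_i)|$ and $\xi_i^>=|K^>*(\bar\mu_{t'}-f_{t'})(\bar x_i)|$. By (\ref{eq:rows}) and Schur's test, the last term defines a bounded operator on $\ell^p$.

The sum defining $\xi_i^<$ has at most $n$ non-zero terms, and $|x_i-x_j|$ is comparable with $|\wt x_i-\wt x_j|$. Since $p\gamma=d$, Lemma \ref{lm:cluster} gives
\[
\E\,\one_\cG(\xi_i^<)^p\lesssim N^{1-p}\int_{c_0b\le|x|\le2R}|x|^{-d}dx\lesssim N^{1-p}\log N .
\]
For independent centred real variables and $1\le p\le2$, one has $\E|\sum X_j|^p\le2\sum\E|X_j|^p$; see \cite{BE}. Conditioning on $\bar z_i$, we obtain the same bound for $\E(\xi_i^>)^p$. Finally, $\E D_i(0)^p\lesssim Nb^d\le\kappa$ and $R^{(d-\gamma)p}\le\kappa\le N^{1-p}$. Gronwall's inequality shows that
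\begin{equation}\label{eq:Dp}
\E\,\one_\cG\,\frac1N\sum_iD_i(T)^p\lesssim N^{1-p}\log N .
\end{equation}
By (\ref{eq:coupling}), we may replace $\bar z_i(t)$ by $\Phi_t(z_i(0))$ in this estimate. Markov's inequality completes the proof.
\end{proof}

\section{Computation of the remainder}\label{sec:rem}

We now prove Lemma \ref{lm:rem}. Write $D_i=D_i(T)$. By (\ref{eq:Dp}), after removing an event of vanishing probability from $\cG$, we have
\begin{equation}\label{eq:Dbounds}
\frac1N\sum_iD_i^p\prec\kappa,\qquad\frac1N\sum_iD_i\le N^{-\theta/2}.
\end{equation}
The decomposition of $K$ induces decompositions $\cB_t=\cB_t^<+\cB_t^>$ and $\cR_N=\cR_N^<+\cR_N^>$.

We begin with $\cR_N^>$, omitting the index $t$. Let $I_1=\{i:D_i>\lambda^{1/4}\}$, so that $|I_1|/N\prec\kappa\lambda^{-1/2}$. Let $\mu'$ be obtained from $\mu$ by replacing $z_i$ with $\bar z_i$ for $i\in I_1$. Then
\[
\cB^>(\mu-f,\mu-f)-\cB^>(\mu'-f,\mu'-f)=\cB^>(\mu-\mu',\mu-f)+\cB^>(\mu'-f,\mu-\mu').
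\]
The fields $K^>*(\mu-f)$ and $K^>*(\nabla_v\ph\,(\mu'-f))$ are $\prec\lambda$ on $B$. This follows from Proposition \ref{prop:good}(d), from (\ref{eq:secant}), and from (\ref{eq:rows}) with $\alpha_j=\min(1,D_j)$. Since $\mu-\mu'$ has total variation at most $2|I_1|/N$, the difference above is $\prec\kappa\lambda^{1/2}$.

Next we expand $\cB^>(\mu'-f,\mu'-f)$ in the displacements $z_i-\bar z_i$, $i\notin I_1$. They are $o(R)$, so $g$ varies by a bounded factor along the interpolating segments. Taylor's formula and (\ref{eq:rows}) give
\[
|\cB^>(\mu'-f,\mu'-f)|\lesssim|\cB^>(\bar\mu-f,\bar\mu-f)|+\frac1N\sum_{i\notin I_1}\big(\xi_iD_i+D_i^2\big).
\]
Here $\xi_i$ is the sum of the absolute values, at $\bar x_i$, of the fields in Proposition \ref{prop:good}(d) and of their gradients. By independence, $\E\xi_i^2\lesssim\Sigma$. The first term on the right is a quadratic statistic of independent variables, centred in both arguments. Its expectation is therefore $\lesssim N^{-1}(1+(N\Sigma)^{1/2})\lesssim\Sigma$. Moreover,
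\[
\frac1N\sum_{i\notin I_1}D_i^2\prec\kappa\lambda^{(2-p)/4}\le\kappa\omega^{1/4}.
\]
Integrating in time and using (\ref{eq:omega}), we conclude that, with probability tending to one,
\begin{equation}\label{eq:long}
|\cR_N^>|\prec\kappa\omega^{1/4}.
\end{equation}

For the short-range part we use
\[
\cB^<(\mu-f,\mu-f)=\cB^<(\mu,\mu)-\cB^<(f,f)-\cB^<(\mu-f,f)-\cB^<(f,\mu-f).
\]
In the last two terms, $\mu-f=(\mu-\bar\mu)+(\bar\mu-f)$ is tested against deterministic functions with $C^1$ norm $O(R^{d-\gamma})$. By (\ref{eq:Dbounds}) and (\ref{eq:par}), their time integrals are $o(\kappa)$ in probability. In the first term we replace $z_i$ by $\wt z_i$. By Proposition \ref{prop:comp} and Lemma \ref{lm:cluster}, the expectation of the error on $\cG$ is
\[
\prec\lambda\int_{|x|\le2R}|x|^{-\gamma-1}dx\prec\kappa\omega .
\]
Up to these errors, $\cR_N^<$ equals
\begin{equation}\label{eq:short}
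\frac1{N^2}\sum_{i<j}\wt\psi_{ij}-\frac12\int_0^T\langle f_t\otimes f_t,h_t\rangle\,dt,\qquad\wt\psi_{ij}=\int_0^Th_t(\wt z_i(t),\wt z_j(t))\,dt,
\end{equation}
where
\[
h_t(z,z_*)=K^<(x-x_*)\cdot\big(\nabla_v\ph_t(z)-\nabla_v\ph_t(z_*)\big).
\]
On $\cG$, the absolute value of (\ref{eq:short}) has expectation $O(R^{d-\gamma})$. If $\gamma<(\frac12+\theta)d$, then $\kappa\le N^{-2/3}$, and all contributions found so far are $o(N^{-1/2})$. This proves the second assertion of Lemma \ref{lm:rem}.

From now on let $\gamma\ge(\frac12+\theta)d$. Then (\ref{eq:long}) and the errors above are $o(\kappa)$, and it remains to evaluate (\ref{eq:short}). Let $\psi_{ij}$ be defined like $\wt\psi_{ij}$, but along the solution of (\ref{eq:trunc}) in which only the particles $i$ and $j$ are present. Let $P_t$ be the image of $f_0\otimes f_0\,\one(|x-x_*|\ge b)$ under this two-particle flow. It is bounded and has bounded support, uniformly in $N$. We claim that
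\begin{equation}\label{eq:isolate}
\E\,\one_{\Omega_T}|\wt\psi_{12}-\psi_{12}|\lesssim\kappa_RR^{d-\gamma}=o(\kappa).
\end{equation}
The two integrands agree at time $t$ unless a third particle has come within distance $R$ of particle $1$ or $2$ by that time. On this event $|\cC(\{1,2\},t)|\ge3$, and Lemma \ref{lm:cluster} bounds the contribution of $\wt\psi_{12}$ as claimed.

For the contribution of $\psi_{12}$, note that until the first such contact the pair and the other $N-2$ particles evolve separately. Take a time grid of mesh $R$, and the last grid time not exceeding the time of contact. Up to this grid time, the isolated system of $N-2$ particles has speeds at most $W$, and at this time one of its particles is within distance $CR$ of the isolated pair. For fixed $z_1(0),z_2(0)$, Lemma \ref{lm:cluster} shows that this has $F_{N-2}$-probability $\lesssim R^{-1}NR^d=\kappa_R$. Together with (\ref{eq:fact}) and $\langle P_t,|h_t|\rangle\lesssim R^{d-\gamma}$, this proves (\ref{eq:isolate}).

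Now let $U_N=N^{-2}\sum_{i<j}\psi_{ij}$. We have $|\psi_{12}|\lesssim b^{-\gamma}=N/b$. Also, $\psi_{12}=0$ unless the two characteristics come within distance $R$. For fixed $z_1(0)$, this restricts $z_2(0)$ to a set of $f_0$-measure $O(R^{d-1})$. Using (\ref{eq:marg}), and distinguishing equal, overlapping and disjoint pairs, we find
\[
{\rm Var}\,U_N\lesssim b^{-2}\Big(\frac{\kappa_R}N+\frac{\kappa_R^2}N+Nb^d\kappa_R^2\Big)=o(\kappa^2).
\]
The last step uses (\ref{eq:par}) and $N\kappa\ge N^{2\theta}$. Again by (\ref{eq:marg}),
\[
\E U_N=\frac12\int_0^T\langle P_t,h_t\rangle\,dt+o(\kappa).
\]
Lemma \ref{lm:rem} is thus a consequence of the following statement about two particles, which is proved in the next section.

\begin{proposition}\label{prop:pair}
Under the assumptions of Theorem \ref{thm:main}, and for $\gamma\ge(\frac12+\theta)d$,
\[
\lim_{N\to\infty}\frac1{2\kappa}\int_0^T\langle P_t-f_t\otimes f_t,h_t\rangle\,dt=m_T .
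\]
\end{proposition}

\section{Few-body estimates}\label{sec:few}

Two deterministic statements remain to be proved. We start with the covering bound used in Section \ref{sec:comp}.

\begin{proof}[Proof of Lemma \ref{lm:cover}]
We use induction on $n$, the case $n=1$ being trivial. Let $\delta=n^{-3/2}$ and $\eps_n=\min(\delta/32,\eps_{n-1}/2)$. We may assume that there are exactly $n$ particles and that $w^2/2$ is the maximum of the internal energy $\cE$ on $J$.

Let $\xi\in\bR^{dn}$ be the positions relative to the centre of mass, and $U$ the potential energy. Then $\ddot\xi=-\nabla U+G$ with $|G|\le L|\xi|$. We choose the origin of time at a minimum of $|\xi|$ on $J$, and write $|\xi(0)|=w\sigma$. Thus
\begin{equation}\label{eq:xi}
w\sigma\le|\xi(t)|\le w(\sigma+|t|).
\end{equation}
We will use that $n$ centred points $\xi_i$ can always be divided into two non-empty groups at distance at least $\delta|\xi|$. Indeed, their diameter is at least $|\xi|/\sqrt n$, so the graph joining points at distance less than $\delta|\xi|$ is disconnected.

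We first show that $J$ is a union of at most $m_n$ intervals $J_\alpha$, on each of which a fixed division into two groups satisfies
\begin{equation}\label{eq:gap}
\text{distance between the groups}\ \ge c_nw|t| .
\end{equation}
Here $m_n$ and $c_n>0$ depend only on $n$. Set $t_1=16\sigma/\delta$. We cut $J\cap[-t_1,t_1]$ into at most $128\delta^{-2}+1$ intervals of length at most $\delta\sigma/4$. At the beginning of each of them there is a gap $\delta w\sigma$, by (\ref{eq:xi}), and half of it persists. This gives (\ref{eq:gap}) for $|t|\le t_1$.

Suppose next that $t_1\in J$, so that $\sigma\le|J|$. Since $\xi\cdot\nabla U=-sU$, the quantity $\Pi=|\xi-t\dot\xi|^2+2t^2U$ obeys the pseudo-conformal law
\[
\dot\Pi=2(2-s)tU-2t(\xi-t\dot\xi)\cdot G .
\]
As $s\ge2$, we obtain, for $t\ge0$,
\[
\sqrt{\Pi(t)}\le w\sigma+w\int_0^tt'(\sigma+t')L(t')\,dt' .
\]
Consequently, both $\sqrt{\Pi(t_1)}/t_1$ and $\int_{J\cap[t_1,\infty)}\sqrt{\Pi}\,t^{-2}dt$ are at most $w(\delta/16+2\eps_n)\le w\delta/8$. The second bound shows that $\xi(t)/t$ varies by at most $w\delta/8$ for $t\ge t_1$. Furthermore, $\sqrt{2\cE}$ varies on $J$ by at most $\int_J|G|\le2\eps_nw$. By the triangle inequality,
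\[
|\xi(t_1)|/t_1\ge\sqrt{2\cE(t_1)}-\sqrt{\Pi(t_1)}/t_1\ge w/2 .
\]
The points $\xi_i(t_1)/t_1$ therefore have a gap $\delta w/2$, and half of it persists for $t\ge t_1$. The case $t\le-t_1$ is symmetric. This proves (\ref{eq:gap}).

In the rest of the proof, $c$ and $C$ depend only on $n,s,\Gamma$. Put $\tau=w^{-1-2/s}$ and $X=\log_2(2+|J|/\tau)$. If $|t|\ge\tau$ and $i,j$ belong to different groups, (\ref{eq:gap}) gives
\begin{equation}\label{eq:tidal}
\Gamma|y_i-y_j|^{-s-2}\le C\tau^s|t|^{-s-2}\le C\tau^2t^{-4}.
\end{equation}
Each group therefore satisfies equations of the form assumed in the lemma, with $L$ replaced by $L+C\tau^2t^{-4}$. Its internal energy is at most $w^2/2$. For a constant $M\ge2$, consider the intervals
\[
I_k^\pm=\big\{t:\ \tau M^{2^k}\le\pm t\le\tau M^{2^{k+1}}\big\},\qquad k\ge0 .
\]
We have $|I_k^\pm|\int_{I_k^\pm}C\tau^2t^{-4}dt\le C/M\le\eps_n$ if $M$ is large. Hence the induction hypothesis applies to both groups on every piece $I=I_k^\pm\cap J_\alpha$.

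At most $2m_n$ pieces are incomplete, that is, different from the whole of $I_k^\pm$. For the complete pieces, $M^{2^{k+1}}\le|J|/\tau$. There are at most $2\log_2X$ of them, and the logarithms of their lengths grow geometrically. Thus
\begin{equation}\label{eq:pieces}
\sum_I\log_2(2+|I|/\tau)\le(8+2m_n)X .
\end{equation}

The energy bound implies $|y_i-y_j|\ge cw^{-2/s}$, so $\cN(h)=0$ for $h<c\tau$. At most $X+C$ scales remain. For each of them, we first cover the set $\{|t|\le2h+C_1\tau\}$ by $5+2C_1\tau/h$ intervals. If $C_1\ge M$ is large, then, by (\ref{eq:tidal}), pairs from different groups do not contribute outside this set. The set also contains all complete pieces shorter than $h$. Each incomplete piece shorter than $h$ requires one more interval. On the pieces with $|I|\ge h$ we use the coverings for the two groups. Summing over $h$, and using (\ref{eq:pieces}) and the induction hypothesis, we get
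\[
\sum_h\cN(h)\le\big[5+2m_n+2a_{n-1}(8+2m_n)\big]X+C(1+\log_2X).
\]
Since $C\log_2X\le X+C'$, the claim follows, with $a_n$ depending only on $n$.
\end{proof}

Finally, we compute the contribution of an isolated pair. The collision operator first appears in the form introduced by Bogoliubov \cite{Bo}, which we then identify with (\ref{eq:Q}).

\begin{proof}[Proof of Proposition \ref{prop:pair}]
We substitute $x_*=x-b\zeta$. Since $b^{d-\gamma}=\kappa$,
\begin{equation}\label{eq:scaled}
\begin{split}
\kappa^{-1}\langle P_t-f_t\otimes f_t,h_t\rangle=\int&\chi(b|\zeta|/R)\,K(\zeta)\cdot\big(\nabla_v\ph_t(x,v)-\nabla_v\ph_t(x_*,v_*)\big)\\
&\times(P_t-f_t\otimes f_t)\,d\zeta\,dx\,dv\,dv_* .
\end{split}
\end{equation}
The variables $x,v,v_*$ range over a fixed bounded set. Let $u=v-v_*$. The region $|u|\le b^{1/2}$ contributes $O(b^{d/2}(R/b)^{d-\gamma})=o(1)$. We may therefore assume $|u|\ge b^{1/2}$ and $|\zeta|\le R/b$.

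Let $b\zeta(\sigma)$ be the relative position at time $t-b\sigma$, for $0\le\sigma\le t/b$. It satisfies $|\zeta''|\le2|\zeta|^{-\gamma}+Hb^2|\zeta|$. We compare it with $\zeta_0(\sigma)=\zeta(0)-\sigma u$. Let $\beta=|\zeta_0(\sigma_0)|$ be the minimum of $|\zeta_0|$ over $\sigma\ge0$, so that $|\zeta_0(\sigma)|\gtrsim\beta+|u||\sigma-\sigma_0|$. Put $\eps=\beta^{-s}|u|^{-2}$, and suppose that $\beta\ge2$ and that $\eps$ is smaller than a suitable constant.

As long as $|\zeta-\zeta_0|\le|\zeta_0|/2$, we have
\begin{equation}\label{eq:impulse}
\int_0^\sigma|\zeta|^{-\gamma}d\sigma'\lesssim\eps|u|,\qquad\int_0^\sigma(\sigma-\sigma')|\zeta|^{-\gamma}d\sigma'\lesssim\eps|\zeta_0(\sigma)| .
\end{equation}
The displacement caused by the external field is at most
\[
H(b\sigma)^2\Big(\frac34|\zeta(0)|+\frac14|u|\sigma\Big)\le H(b\sigma)^2|\zeta(0)|+\frac18|\zeta_0(\sigma)|,
\]
because $T^2H\le1/2$. If $|u|\sigma\ge10|\zeta(0)|$, the first term on the right is at most $|\zeta_0(\sigma)|/18$. Otherwise it is at most $100HR^3b^{-2}=o(1)$. By continuity, $|\zeta-\zeta_0|\le|\zeta_0|/2$ therefore holds up to $\sigma=t/b$. In particular, the initial distance is at least $b$, and by (\ref{eq:impulse}) the initial phases differ by $O(\eps)$ from those of the two characteristics. In the cases excluded above, $\eps\gtrsim1$. Hence, in all cases,
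\begin{equation}\label{eq:dom}
|P_t-f_t\otimes f_t|\lesssim\min(1,\beta^{-s}|u|^{-2}).
\end{equation}

Let $r$ be the component of $\zeta$ orthogonal to $u$; then $\beta\ge|r|$. Since $(d-1)/2<s<d-1$,
\begin{equation}\label{eq:int}
\int|\zeta|^{-\gamma}\min(1,|r|^{-s}|u|^{-2})\,d\zeta=C\int_{u^\perp}|r|^{-s}\min(1,|r|^{-s}|u|^{-2})\,dr=C'|u|^{-2(d-\gamma)/s}.
\end{equation}
This is locally integrable in $u$. We may thus apply dominated convergence in (\ref{eq:scaled}) and in its time integral.

Fix $t>0$, $\zeta\ne0$ and $u\ne0$. On bounded intervals of $\sigma$, the rescaled motion converges to the backward solution of (\ref{eq:twobody}). The particles of this solution separate, with distinct asymptotic velocities $v^-,v_*^-$. At a large fixed $\sigma$ they are receding, so $\beta=|\zeta(\sigma)|$ is large. We apply (\ref{eq:dom}) at time $t-b\sigma$, use that $P$ is constant along trajectories, and let first $N\to\infty$ and then $\sigma\to\infty$. This gives $P_t\to f_t(x,v^-)f_t(x,v_*^-)$. The limit of (\ref{eq:scaled}) is therefore
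\begin{equation}\label{eq:bog}
\int\Psi\,\big[f_t(x,v^-)f_t(x,v_*^-)-f_t(x,v)f_t(x,v_*)\big]\,d\zeta\,dx\,dv\,dv_*,
\end{equation}
where $\Psi=K(\zeta)\cdot(\nabla_v\ph_t(x,v)-\nabla_v\ph_t(x,v_*))$. Observe that $\Psi$ is the derivative of $\ph_t(x,v)+\ph_t(x,v_*)$ along (\ref{eq:twobody}).

We insert $\chi(|\zeta|/L)$ in (\ref{eq:bog}) and let $L\to\infty$. For fixed $L$, the second term vanishes, because $\Psi$ is odd in $\zeta$. In the first term we parametrize each orbit by its incoming velocities, now called $v,v_*$, and by its incoming asymptote $\zeta_0(\sigma)=r+\sigma u$. By Liouville's theorem, the volume element becomes $|u|\,dr\,d\sigma\,dv\,dv_*$. We obtain
\[
\int dx\,dv\,dv_*\,f_t(x,v)f_t(x,v_*)\,|u|\int_{u^\perp}dr\int_\bR\big[\chi(|\zeta|/L)\Psi-\chi(|\zeta_0|/L)\Psi_0\big]\,d\sigma .
\]
Here $\Psi_0$ is $\Psi$ evaluated along the free incoming motion; the subtracted term integrates to zero by oddness.

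Let now $\eps=|r|^{-s}|u|^{-2}$. If $\eps$ is small, the argument leading to (\ref{eq:impulse}), started at $\sigma=-\infty$, gives $|\zeta-\zeta_0|\lesssim\eps|\zeta_0|$ and velocity changes $O(\eps)$. The bracket is then $O(\eps|\zeta_0|^{-\gamma})$, uniformly in $L$. For any $\eps$, conservation of energy and angular momentum gives $(|\zeta|^2)''\ge2|u|^2$ and $|\zeta|\ge|r|$. Hence both $\int|\Psi|\,d\sigma$ and $\int|\Psi_0|\,d\sigma$ are $O(|r|^{-s}/|u|)$. The integral over $\sigma$ is thus $\lesssim|u|^{-1}|r|^{-s}\min(1,\eps)$, and (\ref{eq:int}) allows us to pass to the limit $L\to\infty$.

In this limit, $\int\Psi\,d\sigma$ is the bracket in (\ref{eq:Q}), while $\int\Psi_0\,d\sigma$ is odd in $r$ and does not contribute to the principal value. Therefore (\ref{eq:bog}) equals $2\langle Q(f_t),\ph_t\rangle$, and the proposition follows by integration in $t$.
\end{proof}

\begin{thebibliography}{99}

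\bibitem{APST} K. Aoki, M. Pulvirenti, S. Simonella, T. Tsuji: Backward clusters, hierarchy and Wild sums for a hard sphere system in a low-density regime. {\it Math. Models Methods Appl. Sci.} {\bf 25} (2015).

\bibitem{Ay} N. Ayi: From Newton's law to the linear Boltzmann equation without cut-off. {\it Comm. Math. Phys.} {\bf 350} (2017).

\bibitem{BE} B. von Bahr, C.-G. Esseen: Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. {\it Ann. Math. Statist.} {\bf 36} (1965).

\bibitem{Bo} N. N. Bogoliubov: {\it Problems of a Dynamical Theory in Statistical Physics.} Moscow, 1946.

\bibitem{BH} W. Braun, K. Hepp: The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. {\it Comm. Math. Phys.} {\bf 56} (1977).

\bibitem{BDJ} D. Bresch, M. Duerinckx, P.-E. Jabin: A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

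\bibitem{DP} L. Desvillettes, M. Pulvirenti: The linear Boltzmann equation for long-range forces: a derivation from particle systems. {\it Math. Models Methods Appl. Sci.} {\bf 9} (1999).

\bibitem{Do} R. L. Dobrushin: Vlasov equations. {\it Funct. Anal. Appl.} {\bf 13} (1979).

\bibitem{Du} M. Duerinckx: On the size of chaos via Glauber calculus in the classical mean-field dynamics. {\it Comm. Math. Phys.} {\bf 382} (2021).

\bibitem{DJ1} M. Duerinckx, P.-E. Jabin: A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.

\bibitem{DJ2} M. Duerinckx, P.-E. Jabin: Approximate Liouville flow method for mean field. arXiv:2612.40996.

\bibitem{FP} M. Feistl-Held, P. Pickl: On the mean-field limit for the Vlasov--Poisson system. arXiv:2504.01471.

\bibitem{GST} I. Gallagher, L. Saint-Raymond, B. Texier: {\it From Newton to Boltzmann: Hard Spheres and Short-Range Potentials.} European Mathematical Society, 2013.

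\bibitem{HJ} M. Hauray, P.-E. Jabin: Particle approximation of Vlasov equations with singular forces: propagation of chaos. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 48} (2015).

\bibitem{HL1} Z. He, Z. Lin: The mean-field limit for the three-dimensional Coulomb system with independent initial data. arXiv:2612.42283.

\bibitem{HL2} Z. He, Z. Lin: The Newtonian mean-field limit with independent initial data. arXiv:2612.43694.

\bibitem{Il} R. Illner: On the number of collisions in a hard sphere particle system in all space. {\it Transport Theory Statist. Phys.} {\bf 18} (1989).

\bibitem{La} O. E. Lanford: Time evolution of large classical systems. In {\it Lecture Notes in Physics} {\bf 38}, Springer, 1975.

\bibitem{LP} D. Lazarovici, P. Pickl: A mean field limit for the Vlasov--Poisson system. {\it Arch. Ration. Mech. Anal.} {\bf 225} (2017).

\bibitem{NN} P. T. Nam, T. T. Nguyen: Propagation of chaos with singular potentials: a weighted duality approach. arXiv:2611.25687.

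\bibitem{PSS} M. Pulvirenti, C. Saffirio, S. Simonella: On the validity of the Boltzmann equation for short range potentials. {\it Rev. Math. Phys.} {\bf 26} (2014).

\bibitem{Se} S. Serfaty: Mean field limit for Coulomb-type flows. With an appendix by M. Duerinckx and S. Serfaty. {\it Duke Math. J.} {\bf 169} (2020).

\bibitem{Va} L. N. Vaserstein: On systems of particles with finite-range and/or repulsive interactions. {\it Comm. Math. Phys.} {\bf 69} (1979).

\end{thebibliography}

\end{document}
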